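\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\title{Rational polygons of $L^p$-improving and Fourier restriction exponents for analytic submanifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the optimal $(1/p,1/q)$ range of a real-analytic Radon-like operator is, up to its boundary, a polygon with rational vertices. No assumption is made on dimension, codimension or curvature, and polynomial operators of a given degree give only finitely many polygons. A similar statement holds for Fourier extension at even exponents. Both results come from a finiteness theorem for the orders of vanishing of certain Jacobians.
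\end{abstract}

\section{Introduction and Statement of Main Theorems}

Let $\pi_j:\R^n\to\R^{n_j}$, $j=1,2$, be real-analytic submersions defined near the origin. For a smooth cutoff $a$, define the Radon-like operator $T$ by
\begin{equation}\label{T}
\langle Tf,h\rangle:=\int f(\pi_1x)\,h(\pi_2x)\,a(x)\,dx .
\end{equation}
Convolution with a parametrised submanifold $\Gamma$ is the case $x=(y,s)$, $\pi_1x=y-\Gamma(s)$, $\pi_2x=y$. A complex curve in $\C^3$, for instance, is a surface in $\R^6$. Let $\mathcal R$ be the set of $(1/p,1/q)\in[0,1]^2$ such that $T:L^p\to L^q$ is bounded for all $a$ supported in some neighbourhood of $0$, which may depend on $p$ and $q$.

\begin{thm}\label{main}
The closure of $\mathcal R$ is a convex polygon with rational vertices. As $\pi_1,\pi_2$ range over the polynomial submersions in $n$ variables of degree at most $d$, only finitely many polygons occur.
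\end{thm}

It is necessary to take the closure, as an example in Section 5 shows.

The polygon is described by a more general theorem. Let $\pi_j:\R^n\to\R^{n_j}$, $1\le j\le m$, and $g:\R^n\to\R^{n'}$ be arbitrary analytic maps near $0$, with $g(0)=0$. Write $N_\delta$ for the $\delta$-neighbourhood of a set. For $c\in[0,1]^m$ put
$$\mathbf A_r(\delta):=\sup\Big\{\frac{|\Omega|}{\prod_j|N_\delta\pi_j\Omega|^{c_j}}\ :\ \Omega\subset B(0,r),\ |g|\le\delta\text{ on }\Omega\Big\}.$$
For a map $\Phi$ of $u\in\R^n$ into $\R^n$, let $M_j(\Phi,\delta)$ be the list of $n_j\times n_j$ minors of the matrix $\big(D_u(\pi_j\circ\Phi),\ \delta I_{n_j}\big)$. We call $(e,w_0,\dots,w_m)\in\Z^{m+2}$, $e\ge1$, \emph{admissible} if there is a polynomial map $\Phi(t,u)$ with $\Phi(0,u)=0$ and
\begin{equation}\label{adm}
\ord\det D_u\Phi\le w_0,\qquad \ord M_j(\Phi,t^e)\ge w_j\quad(1\le j\le m),\qquad \ord g\circ\Phi\ge e .
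\end{equation}
Here $\ord$ is the order of vanishing in $t$ for generic $u$. Set
$$\sigma(c):=\sup\Big\{\frac{c_1w_1+\dots+c_mw_m-w_0}{e}\ :\ (e,w_0,\dots,w_m)\text{ admissible}\Big\}.$$
We have $-n\le\sigma\le\sum n_j$, the lower bound coming from $\Phi=tu$.

\begin{thm}\label{general}
(a) Given $c$ and $\varepsilon>0$, if $r$ is small enough, then for all small $\delta$
$$\delta^{-\sigma(c)+\varepsilon}\le\mathbf A_r(\delta)\le\delta^{-\sigma(c)-\varepsilon}.$$
(b) The function $\sigma$ is the maximum of finitely many affine functions with rational coefficients. For fixed $m$ and fixed dimensions, polynomial maps $\pi_j,g$ of degree at most $d$ give only finitely many functions $\sigma$.
\end{thm}

The polygon in Theorem \ref{main} is $\{\sigma(1/p,1-1/q)\le0\}$, with $m=2$ and $g=0$.

For averages over real curves the shape of $\mathcal R$ is well understood. Christ \cite{Ch1} treated the moment curve. Tao and Wright \cite{TW} found $\mathcal R$ up to its boundary whenever both maps have one-dimensional fibres, and Stovall \cite{St1} extended this to $m$ maps. There the polygon is read off from the degrees of Lie brackets. For complex polynomial curves in $\C^3$ with the affine weight, Meade \cite{Me} obtained the trapezoid with vertices $(0,0)$, $(\frac12,\frac13)$, $(\frac23,\frac12)$, $(1,1)$.

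Less is known for fibres of general dimension. Christ, Nagel, Stein and Wainger \cite{CNSW} decided when some estimate with $q>p$ holds. Gressman gave a testing criterion on one scaling line \cite{Gr1}, and characterised the operators with the largest possible range \cite{Gr2}. Christ \cite[\S2.1]{Ch2} posed the general problem, and expressed the expectation that finitely many classes of examples account for all the restrictions on $(p,q)$. Theorem \ref{main} establishes this finiteness at the level of the exponents. The difficulty in Theorem \ref{general}(b) is that the degree of $\Phi$ is unbounded, so that \eqref{adm} is a system of partial differential equations, and not a condition on finitely many parameters. Our proof gives no bound for the number of vertices.

The second application concerns the extension operator
$$\mathcal Ef(\xi):=\int_{|s|<r}e^{i\xi\cdot\Gamma(s)}f(s)\,ds$$
of an analytic map $\Gamma$ from a neighbourhood of $0\in\R^k$ to $\R^{n'}$.

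\begin{thm}\label{restr}
Let $q\ge2$ be an even integer. There is a function $\beta$ on $[0,1]$, the maximum of finitely many affine functions with rational coefficients, with the following property. Given $p\in[1,\infty]$ and $\varepsilon>0$, if $r$ is small enough, then for all large $R$
$$R^{\beta(1/p)-\varepsilon}\le\|\mathcal E\|_{L^p\to L^q(B(0,R))}\le R^{\beta(1/p)+\varepsilon}.$$
For fixed $k,n',q$, polynomial maps $\Gamma$ of bounded degree give only finitely many functions $\beta$.
\end{thm}

Sharp restriction theorems for degenerate submanifolds are known for polynomial curves with the affine weight \cite{St2,dD,Me} and, when $p=2$, for surfaces in $\R^3$ \cite{IM}. Theorem \ref{restr} is less explicit than these, but it applies to every analytic submanifold.

Sections 2 and 3 prove Theorem \ref{general}(a), and Section 4 proves (b). Several ideas are borrowed. The passage to a smallest container is a form of the two-ends reduction, as used in \cite{TW}. The use of Brenier maps follows Barthe \cite{Ba}, and polynomial partitioning is due to Guth and Katz \cite{GK}. The integrability of torsion forms is familiar in control theory \cite{AMP}. Proposition \ref{transfer} is an existential analogue, for several derivations, of Scanlon's theorem on valued differential fields \cite{Sc}.

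We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the scale and of the sets and functions being tested, and $A\sim B$ if $A\lesssim B\lesssim A$.

\section{Decomposition into Generic Pieces}

We shall argue by contradiction along a sequence. In this section and the next, sets and maps depend on a suppressed index $\nu$, and $\delta=\delta_\nu\to0$. Dimensions and exponents do not depend on $\nu$. We write $A\lessapprox B$ if, for each $\eta>0$, we have $A\le\delta^{-\eta}B$ for large $\nu$, and $A\approx B$ if also $B\lessapprox A$. A quantity is \emph{small} if it is $O(\delta^a)$ for some $a>0$.

Let $\Omega$ be a Borel set of positive finite measure, with normalised Lebesgue measure $\mu$. A \emph{refinement} consists of passing to a subsequence and to subsets of $\mu$-measure $\gtrapprox1$. A \emph{variable} is a Borel map $u:\Omega\to\R^\ell$ with $\sup|u|\lessapprox1$. All estimates on variables are uniform on $\Omega$.

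Given $r\gtrapprox1$, we can refine so that $u$ stays within $r$ of one of its values $u_0$. A map is \emph{tame} if, for some such $r$, it is smooth on $B(u_0,2r)$, and it and each of its derivatives are $\lessapprox1$ there. We refine, and shrink $r$, without comment. The following facts will be used throughout.

\begin{itemize}
\item[R1.] Suppose that for each $\eta>0$ there are arbitrarily large $\nu$, and subsets of measure at least $\delta^\eta$, on which some estimates hold with loss $\delta^{-\eta}$ for derivatives of order up to $1/\eta$. Choosing one $\nu$ for each $\eta=1,\frac12,\frac13,\dots$ gives a refinement on which they hold with $\lessapprox$. Countably many successive refinements can be merged in the same way.

\item[R2.] By R1, a scalar variable can be made either small or $\approx1$ in modulus. If its modulus is at least $\delta^C$, dyadic pigeonholing makes it $\approx\delta^a$ for some $a$. The \emph{rank} of a matrix variable is the size of its largest minor that is not small. Tame submersions and diffeomorphisms are understood in terms of this rank.

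\item[R3.] Compositions of tame maps are tame, and so are local inverses of tame diffeomorphisms.

\item[R4.] For any $C$, a tame map is within $\delta^C$ in $C^1$ of a tame polynomial of degree $\lessapprox1$. Indeed, take the Taylor polynomial of degree $K$ on a ball of radius at most $\delta^{(C+1)/K}$, and let $K\to\infty$ slowly.

\item[R5.] If $\Phi$ is tame and $|\det D\Phi|\approx\delta^a$ on a ball, then $|\Phi(A)|\approx\delta^a|A|$ for subsets $A$ of a smaller ball. Indeed, the preimages of a point are $\delta^{a+1}$-separated, and each lies within $\delta^{a+2}$ of a nondegenerate preimage under the polynomial of R4, if $C$ is large. By B\'ezout's theorem there are $\lessapprox1$ of them.
\end{itemize}

\begin{defn}
A variable $u\in\R^\ell$ is \emph{generic} if there is no refinement on which $u=\psi(v)+\text{small}$, with $\psi$ tame and $v$ a variable with fewer than $\ell$ components.
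\end{defn}

Genericity is preserved by refinements, small perturbations, tame diffeomorphisms, and passage to a subtuple.

\begin{lemma}\label{gen}
Let $u$ be generic.
\begin{itemize}
\item[(a)] For each $a>0$ there is $b>0$ such that, for large $\nu$, every nonzero polynomial $P$ of degree at most $\delta^{-b}$ satisfies $\mu\{\dist(u,P^{-1}(0))\le\delta^a\}\le\frac12$.
\item[(b)] If $f$ is tame and $|f(u)|\lessapprox\delta^a$, then $\delta^{-a}f$ is tame.
\item[(c)] Let $\psi$ be tame, with $D\psi(u)$ of rank $h$, and let $\psi'$ be a submersion formed from $h$ of its components. Then $\psi'(u)$ is generic, and $\psi(u)=\chi(\psi'(u))+\text{small}$ with $\chi$ tame. In particular, $\psi(u)$ is generic exactly when $\psi$ is a submersion.
\end{itemize}
Moreover:
\begin{itemize}
\item[(d)] Every variable is, up to a small error, a tame function of a generic subtuple of its components.
\end{itemize}
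\end{lemma}

\emph{Proof:} (a) Otherwise, along a subsequence, half of the mass is within $\delta^a$ of a hypersurface of degree $\lessapprox1$. Binyamini and Novikov \cite[Theorem 1]{BN} show that a hypersurface of degree $D$ in $[0,1]^\ell$ is covered by the images of $O(D^{C}K^{\ell})$ maps $\phi$ on $(0,1)^{\ell-1}$, with $|\partial^\alpha\phi|\le\alpha!$ for $|\alpha|\le K$. The constants depend only on $\ell$. Rescale, and let $K\to\infty$ slowly. One of these maps accounts for a refinement. Replacing it by a Taylor polynomial as in R4 contradicts genericity.

(b) Let $P$ approximate $f$ to within $\delta^{a+1}$ as in R4. For $\eta>0$, apply (a) to $P^2-\delta^{2(a-\eta)}$. For half of the points of $\Omega$ this polynomial has no zero in $B(u,\delta^\eta)$, so $|f|\le2\delta^{a-\eta}$ on that ball. By R1, $|f|\lessapprox\delta^a$ on a ball $B(u_0,2r)$. Interpolating with the bounds on derivatives of high order gives the same estimate for each derivative.

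(c) After a tame change of coordinates, $u=(u',u'')$ and $\psi'=u'$. Then $D_{u''}\psi$ is small at $u$, and hence on a ball by (b). Take $\chi(u')=\psi(u',u_0'')$.

(d) Write the variable as $\psi(v)+\text{small}$, with the number of components of $v$ minimal over all refinements. Then $v$ is generic, and (c) applies. \qed

\begin{lemma}\label{container}
Let $\Omega\subset B(0,1)\subset\R^n$ with $|\Omega|\ge\delta^C$. After refinement, $x=\Phi(u(x))$ on $\Omega$, where $u\in\R^n$ is generic, $\Phi$ is tame, and $|\det D\Phi|\approx\delta^{a}$ on a ball, for some $a$.
\end{lemma}

\emph{Proof:} Consider all tame representations $x=\Phi(u)$, on all refinements, with $|\det D\Phi(u)|\lessapprox\delta^a$. The area formula gives $a\le C$, and the supremum of $a$ is attained by R1. For this $a$ we have $|\det D\Phi(u)|\approx\delta^a$, by R2. If $u$ were not generic, Lemma \ref{gen}(d) would give $u=(u',\chi(u')+\delta^bs)$ with $b>0$ and a nonempty tuple of variables $s$. Using $(u',s)$ in place of $u$ would increase $a$. So $u$ is generic, and Lemma \ref{gen}(b) extends the Jacobian estimate to a ball. \qed

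\section{The Geometric Inequality}

Given maps $p_1,\dots,p_m$, put $\rho(A):=|A|/\prod_j|p_jA|^{c_j}$. We call $\Omega$ \emph{extremal} if $|\Omega|\ge\delta^{O(1)}$, and $\rho(A)\lessapprox\rho(\Omega)$ for all $A\subset\Omega$ with $|A|\ge\delta^{O(1)}$. A refinement $\Omega'$ has $\rho(\Omega')\gtrapprox\rho(\Omega)$, so it is extremal too.

\begin{propn}\label{key}
Suppose that $\Omega$ is extremal, that the identity variable $x$ is generic, and that the $p_j$ are tame submersions. Then $\rho(\Omega)\lessapprox1$.
\end{propn}

Extremality is used only through the following dimension count.

\begin{lemma}\label{partition}
Let $\Omega$ be extremal and let $u\in\R^\ell$ be generic. Suppose that for each $j$ we have $u=G_j(y_j',z_j)+\text{small}$, where $G_j$ is tame, the variable $y_j'$ is a function of $p_j(x)$, and the variable $z_j$ has $e_j$ components. Then $\ell\ge\sum_jc_j(\ell-e_j)$.
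\end{lemma}

\emph{Proof:} By R4 we may take the $G_j$ to be polynomials of degree $\lessapprox1$, with errors less than $\delta^a$. Let $D\sim\delta^{-b}$, with $b$ from Lemma \ref{gen}(a). Polynomial partitioning \cite{GK}, applied to the law of $u$, gives a nonzero polynomial $P$ of degree at most $D$ such that $\{P\ne0\}$ has $O(D^\ell)$ components $O$, each of mass $O(D^{-\ell})$. Let $A_O$ be the set where $u\in O$ and $\dist(u,P^{-1}(0))>\delta^a$. These sets carry half of the mass, so $\gtrsim D^\ell$ of them have $\mu(A_O)\gtrsim D^{-\ell}$.

For fixed $y_j'$, the set $\{P\circ G_j(y'_j,\cdot)\neq0\}\subset\R^{e_j}$ has $\lessapprox D^{e_j}$ components. So each fibre of $p_j$ meets $\lessapprox D^{e_j}$ of the $A_O$, and $\sum_O|p_jA_O|\lessapprox D^{e_j}|p_j\Omega|$. Therefore some $O$ satisfies both $\mu(A_O)\gtrsim D^{-\ell}$ and $|p_jA_O|\lessapprox D^{e_j-\ell}|p_j\Omega|$ for all $j$. Extremality gives $D^{-\ell}\lessapprox D^{\sum c_j(e_j-\ell)}$. \qed

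\medskip
The next lemma replaces systems of one-forms, which need not be integrable, by a formal submanifold. Its proof is postponed until the proposition has been established.

\begin{lemma}\label{pfaff}
Let $F$ be a field of characteristic zero with coordinates $z_1,\dots,z_\ell\in F$ and commuting derivations $\partial/\partial z_i$. For each $j$, let $q_j\in F^{\ell_j}$ have independent differentials, spanning a space $V_j$. Let $I_j\subset V_j$ be spanned by forms $\sum_la_l\,dq_{j,l}$ with $da_l\in V_j$. Suppose that
$$\dim\sum_jI_j<\sum_jc_j\dim I_j .$$
Then there are integers $h,h_j$ with $\ell-h<\sum_jc_j(\ell_j-h_j)$, a purely transcendental extension $E$ of $F$, and $\psi\in E[[s_1,\dots,s_h]]^\ell$, such that $\psi(0)=0$, $D\psi(0)$ has rank $h$, and the Taylor series $q_j(z+\psi(s))$ has Jacobian of rank at most $h_j$ in $s$.
\end{lemma}

\emph{Proof of Proposition \ref{key}:} Suppose that $\rho(\Omega)\ge\delta^{-\kappa}$ along a subsequence, with $\kappa>0$. We may take $\Omega$ compact. Write $y_j=p_j(x)$.

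\emph{Step 1: one-forms from optimal transport.} By the theorems of Brenier and McCann \cite[Chapters 2 and 4]{Vi}, there are convex functions $\varphi_j$ on $\R^{n_j}$ with $|\nabla\varphi_j|\le1$ and $\det D^2\varphi_j\sim|p_j\Omega|^{-1}$ almost everywhere on $p_j\Omega$. Hessians are taken in the sense of Alexandrov. Put
$$A_j:=I+D^2\varphi_j(y_j),\qquad M:=I+\sum_jDp_j^{\,T}A_j\,Dp_j .$$
Each $\varphi_j$ is a supremum of affine functions of slope at most $1$. So, for a large $L\lessapprox1$, the function $L|x|^2+\sum\varphi_j\circ p_j$ is convex on our ball, with Hessian at least $M$ almost everywhere. Its gradient is $\lessapprox1$, so its Monge--Amp\`ere mass is $\lessapprox1$, and $\int_\Omega\det M\lessapprox1$. On half of $\Omega$, then,
$$\det M\lessapprox|\Omega|^{-1}\lesssim\delta^\kappa\prod_j(\det A_j)^{c_j}.$$

All eigenvalues of $M$ and of the $A_j$ now lie between $1$ and $\delta^{-O(1)}$. Refine so that each is $\approx$ a fixed power of $\delta$. Let $r(\tau)$ and $r_j(\tau)$ count the eigenvalues of $M$ and $A_j$ which exceed $\delta^{-\tau}$. The last display says that $\int_0^\infty(r-\sum c_jr_j)\,d\tau\le-\kappa$. Fix $\tau$, different from the exponents of the eigenvalues, with $r<\sum c_jr_j$.

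Let $\theta_{j,i}$, $i\le r_j$, be orthonormal eigenvectors for the $r_j$ largest eigenvalues of $A_j$, chosen as Borel functions of $y_j$. Since $M\ge Dp_j^TA_jDp_j$, the covectors $\theta_{j,i}\cdot dp_j$ are small on the unit eigenvectors of $M$ with eigenvalue below $\delta^{-\tau}$. Together they therefore have rank at most $r$.

\emph{Step 2: making the forms smooth.} By Lemma \ref{gen}(d), the variable $(y_j,\theta_j)$ has a generic subtuple $y_j'\in\R^{\ell_j}$, and $(x,y_1',\dots,y_m')$ has a generic subtuple $z\in\R^\ell$, such that up to small errors
$$y_j=Y_j(y_j'),\qquad\theta_j=\Theta_j(y_j'),\qquad x=\chi(z),\qquad y_j'=q_j(z),$$
with tame maps. Note that $y'_j$ is a function of $p_j(x)$. By Lemma \ref{gen}(c), $y_j$ is generic, and $Y_j$ and $q_j$ are submersions. Hence for each $j$ the forms
$$\omega_{j,i}:=(\Theta_{j,i}\circ q_j)\cdot d(Y_j\circ q_j)$$
have rank $r_j$. The map $Y_j\circ q_j-p_j\circ\chi$ is small at $z$, and so is its derivative, by Lemma \ref{gen}(b). Thus all the $\omega_{j,i}$ together have rank at most $r$.

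\emph{Step 3: a foliation.} Consider the countable $\Q$-algebra generated by the coordinates, the components of the $q_j$, the coefficients of $\omega_{j,i}$ in the basis $dq_j$, and all their derivatives. Refine so that each element is small or $\approx1$ at $z$. The small elements form a prime ideal $\mathfrak p$, which is closed under differentiation by Lemma \ref{gen}(b). Lemma \ref{pfaff} applies to the fraction field $F$ of the quotient.

We need the elements of $\mathfrak p$ to be small with a common exponent. By the theory of characteristic sets \cite[Chapter IV, \S9]{Ko}, there are a finite set $\mathcal C\subset\mathfrak p$ and an element $H\notin\mathfrak p$ such that each $f\in\mathfrak p$, multiplied by some power of $H$, lies in the differential ideal generated by $\mathcal C$. If the elements of $\mathcal C$ are $O(\delta^a)$, Lemma \ref{gen}(b) gives $|f(z)|\lessapprox\delta^a$ for all $f\in\mathfrak p$.

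Truncate $\psi$ at degree $K$. Give the indeterminates of $E$ rational values that keep the denominators nonzero and preserve the rank of $D\psi(0)$. This yields a tame map $\psi(z,s)$ for which the minors of size $h_j+1$ of $D_s\,q_j(z+\psi(z,s))$ are $\lessapprox\delta^a+|s|^K$ on a ball. Restrict to $|s|\le\delta^{1/K}$ and let $K\to\infty$, using R1. We obtain a tame $\psi$ for which these minors are small on a ball.

Let $\zeta$ range over a coordinate $(\ell-h)$-plane through $z_0$ transverse to $D_s\psi(z_0,0)$. Then $(\zeta,s)\mapsto\zeta+\psi(\zeta,s)$ is a tame diffeomorphism. In these coordinates $z$ becomes a generic variable $(\zeta,s)$, and the map $(\zeta,q_j)$ has rank at most $\ell-h+h_j$. By Lemma \ref{gen}(c), up to a small error $\zeta$ is a tame function of $y_j'$ and of at most $\ell-h+h_j-\ell_j$ of its own components. Lemma \ref{partition}, applied to $\zeta$, gives $\ell-h\ge\sum c_j(\ell_j-h_j)$. This is a contradiction. \qed

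\medskip
\emph{Proof of Lemma \ref{pfaff}:} Let $E$ be obtained from $F$ by adjoining indeterminates, which we regard as further coordinates. Let $\Lambda$ be the $E$-vector space with the differentials of all coordinates as a basis. A vector field is any linear functional on $\Lambda$. It acts on $E$ as a derivation, and the usual calculus of forms applies. We write $V$ and $V_j$ for the $E$-spans of the $dz_i$ and of the $dq_{j,l}$.

Commuting vector fields $D_1,\dots,D_r$ make $\Lambda$ a module over the ring $\D=E[D_1,\dots,D_r]$ of formal differential operators, by Lie differentiation. We call these data a \emph{system} if $V$ generates $\Lambda$. Since $\D$ is a left and right Noetherian domain, its modules have a rank, which is additive in exact sequences. Put
$$\mathcal N:=\ker(\D\otimes_EV\to\Lambda),\quad\mathcal N_j:=\mathcal N\cap(\D\otimes V_j),\quad\phi:=\rk\mathcal N-\sum_jc_j\rk\mathcal N_j .$$

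Let $\Lambda_j$ be the span of the forms $dD^\beta q_{j,l}$, and let $E_j$ be the field $\{f\in E:df\in\Lambda_j\}$. Call a submodule of $\D\otimes V_j$ \emph{basic} if it is spanned over $E$ by vectors whose coordinates in the basis $D^\beta\otimes dq_{j,l}$ lie in $E_j$. Sums and intersections of basic modules are basic. The module $\mathcal N_j$ is basic. Indeed, if $df=\sum a_i\,df_i$ with independent $df_i$, then $\sum da_i\wedge df_i=0$, so each $da_i$ lies in the span of the $df_i$.

\emph{Step 1.} We claim that if $\mathcal S_j\supset\mathcal N_j$ are basic and $\mathcal S=\mathcal N+\sum\mathcal S_j$, then there is another system with
\begin{equation}\label{improve}
\phi'\le\rk\mathcal S-\sum_jc_j\rk\mathcal S_j .
\end{equation}
Choose an $E$-basis $(e_\alpha)$ of the quotient $\Lambda_0=(\D\otimes V)/\mathcal S$ of $\Lambda$. For $\theta\in\Lambda$, let $\theta_\alpha$ be the coordinates of its image. Adjoin indeterminates $u_{\alpha,k}$, $k\ge0$, to form $E'$, and put $\langle\theta\rangle=\sum\theta_\alpha u_{\alpha,0}$. Define
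$$D_0f=\langle df\rangle\ \ (f\in E),\qquad D_0u_{\alpha,k}=u_{\alpha,k+1},\qquad D_iu_{\alpha,k}=D_0^k\langle D_ie_\alpha\rangle .$$
Then $D_i\langle\theta\rangle=\langle D_i\theta\rangle$, and it follows that $D_0,\dots,D_r$ commute. Cartan's formula $D_0\theta=d\langle\theta\rangle+\iota_{D_0}d\theta$ gives
$$D_0^{k+1}\theta\equiv\sum_\alpha\theta_\alpha\,du_{\alpha,k}\quad\text{modulo $E'\Lambda$ and the $du_{\alpha,l}$ with $l<k$.}$$
So we have a system. Moreover, if forms $\theta^i$ are $\D$-independent in $\Lambda_0$, then the forms $D_0^{k+1}D^\beta\theta^i$ are $E'$-independent. Thus $\rk\Lambda'\ge\rk\Lambda_0$, that is, $\rk\mathcal N'\le\rk\mathcal S$.

Next, take $\rk\mathcal S_j$ independent elements $P\in\mathcal S_j$ with coordinates in $E_j$. The image $\theta\in\Lambda$ of such a $P$ has $\langle\theta\rangle=0$ and $d\theta\in\Lambda_j\wedge\Lambda_j$. Hence $D_0\theta\in E'\Lambda_j$. This gives a relation $D_0P-\tilde P\in\mathcal N_j'$ in which $\tilde P$ does not involve $D_0$. These relations are independent, because their leading coefficients in $D_0$ are. So $\rk\mathcal N_j'\ge\rk\mathcal S_j$, and \eqref{improve} follows.

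\emph{Step 2.} Apply Step 1 with $r=0$ and $\mathcal S_j=I_j$ to get a system with $\phi<0$. As $\phi$ takes finitely many values, we may fix a system with $\phi$ minimal.

For $\lambda\in\Q^r$, the automorphism $\tau_\lambda:D_i\mapsto D_i+\lambda_i$ acts on $\D\otimes V$, preserving ranks and basic modules. Let $\mathcal T$ be a finite intersection of modules $\tau_\lambda\mathcal N$. Put $\mathcal T_j=\mathcal T\cap(\D\otimes V_j)$, which is basic, and $\phi(\mathcal T)=\rk\mathcal T-\sum c_j\rk\mathcal T_j$. By additivity of rank,
$$\phi(\mathcal T\cap\mathcal N)=\phi(\mathcal T)+\phi-\Big[\rk(\mathcal T+\mathcal N)-\sum_jc_j\rk(\mathcal T_j+\mathcal N_j)\Big].$$
The bracket is at least $\phi$, by \eqref{improve} and minimality. By induction, $\phi(\mathcal T)\le\phi<0$ for all such $\mathcal T$.

Take $\mathcal T$ of least rank. Let $\Theta\subset\Lambda$ be the torsion submodule, and let $\overline{\mathcal N}$ be its preimage in $\D\otimes V$. Nested saturated modules of equal rank coincide, so the saturation of $\mathcal T$ is $\overline{\mathcal T}=\bigcap_{\lambda\in\Q^r}\tau_\lambda\overline{\mathcal N}$. If $P=\sum D^\beta\otimes v_\beta$ lies in $\overline{\mathcal T}$, so do the coefficients of the polynomial $\lambda\mapsto\tau_\lambda P$. Those of top degree have the form $1\otimes v_\beta$. By descending induction, $\overline{\mathcal T}=\D\otimes U$, where $U=V\cap\Theta$. Therefore
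$$\dim U<\sum_jc_j\dim(U\cap V_j).$$
We set $h=\ell-\dim U$ and $h_j=\ell_j-\dim(U\cap V_j)$.

\emph{Step 3.} The module $W=\Lambda/\Theta$ is finitely generated and torsion-free, so it embeds in a free module. Filtering by the order in the first factor shows that $W\otimes_EW$, with the Leibniz action, is torsion-free. The exterior derivative induces a $\D$-linear map $\Theta\to W\wedge W$, which must then vanish. Hence the vector fields annihilating $\Theta$ form a Lie algebra $\mathcal L$. Its restrictions to $V$ and $V_j$ have dimensions $h$ and $h_j$.

Choose $X_1,\dots,X_h\in\mathcal L$ independent on $V$. Put $X=\sum s_iX_i$ and $\psi=e^Xz-z$. By the chain rule, $e^Xq_j$ is the Taylor series $q_j(z+\psi(s))$. Also
$$\partial_{s_i}e^Xq_j=e^X(Y_iq_j),\qquad Y_i=\sum_{k\ge0}\frac{(-\operatorname{ad}X)^k}{(k+1)!}X_i\in\mathcal L[[s]].$$
The vectors $Y_iq_j$ span a space of dimension at most $h_j$, and $e^X$ is a ring automorphism of $E[[s]]$. This gives the rank bound. \qed

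\medskip
\emph{Proof of Theorem \ref{general}(a):} For the lower bound, let $\Phi$ satisfy \eqref{adm}. Take $\Omega=\Phi(t,B(0,1))$ and $\delta=Ct^e$. Then $|g|\le\delta$ on $\Omega$, and $|\Omega|\gtrsim t^{w_0}$ by B\'ezout's theorem and the area formula. To estimate $|N_\delta\pi_j\Omega|$ we may replace $\pi_j$ by a Taylor polynomial of high degree. The map $(u,\omega)\mapsto\pi_j\Phi(t,u)+\delta\omega$, on a product of unit balls, then has a semialgebraic section of bounded complexity, and hence of bounded $n_j$-dimensional measure. The area formula gives $|N_\delta\pi_j\Omega|\lesssim t^{w_j}$, as required.

Suppose that the upper bound fails. Then there are $r_\nu\to0$ and $\delta\to0$ with $\mathbf A:=\mathbf A_{r_\nu}(\delta)\ge\delta^{-\sigma-\varepsilon}$. Choose $\Omega$ attaining half of this supremum, so that $|\Omega|\ge\delta^{O(1)}$. Write $x=\Phi(u)$ by Lemma \ref{container}, with $|\det D\Phi|\approx\delta^{a_0}$.

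We remove the neighbourhoods by adding variables $\omega_j$ in the unit balls $B_j\subset\R^{n_j}$. Put $\tilde\Omega=\Omega\times\prod B_j$ and $\tilde\pi_j(x,\omega)=\pi_jx+\delta\omega_j$. For these maps, $\rho(\tilde\Omega)\gtrapprox\mathbf A$.

The set $\tilde\Omega$ is extremal. To see this, let $A\subset\tilde\Omega$ with $|A|\ge\delta^{O(1)}$, and put $f_j(y)=\delta^{-n_j}|\tilde\pi_jA\cap B(y,\delta)|$. Then $|A|\le\int_\Omega\prod f_j\circ\pi_j$. By pigeonholing, there are $\lambda_j\lesssim1$ with $|A|\lessapprox|\Omega'|\prod\lambda_j$, where $\Omega'\subset\Omega$ is the set on which every $f_j\circ\pi_j\ge\lambda_j$. The Vitali lemma gives $|N_\delta\pi_j\Omega'|\lesssim|\tilde\pi_jA|/\lambda_j$. Since $c_j\le1$, we get $\rho(A)\lessapprox\mathbf A$.

The variable $\tilde u=(u,\omega)$ is generic. Otherwise, by Lemma \ref{gen}(d), one component would be a tame function of the others, up to a small error. For a component of $\omega$, this can happen only on a set of small measure. For a component of $u$, we could fix $\omega$ by Fubini's theorem and contradict the genericity of $u$.

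Next we factor $P_j(\tilde u)=\pi_j\Phi(u)+\delta\omega_j$. The maximal minors of $DP_j$ are $M_j(\Phi,\delta)$. Refine so that a fixed one is the largest, and is $\approx\delta^{a_j}$. Write $\tilde u=(u',u'')$, where $u'$ corresponds to its columns. By Cramer's rule and Lemma \ref{gen}(b), the matrix $H=-(D_{u'}P_j)^{-1}D_{u''}P_j$ is tame. Move $u''$ to $u_0''$ along a segment while solving $du'=H\,du''$, and let $p_j(\tilde u)$ be the final value of $u'$. On a sufficiently small ball, $p_j$ is a tame submersion. As $P_j$ is constant along the path, $P_j=\Phi_j\circ p_j$, where $\Phi_j=P_j(\cdot,u''_0)$ has Jacobian $\approx\delta^{a_j}$.

By R5, passing from $(x,\omega)$ and $\tilde\pi_j$ to $\tilde u$ and $p_j$ divides every ratio $\rho(A)$ by a factor $\approx\delta^{a_0-\sum c_ja_j}$. So Proposition \ref{key} applies in the new coordinates, and gives $\mathbf A\lessapprox\delta^{a_0-\sum c_ja_j}$. Hence $\sum c_ja_j-a_0\ge\sigma+\varepsilon$.

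Choose rationals $b_0>a_0$ and $b_j<a_j$ with $\sum c_jb_j-b_0>\sigma$. For a fixed, sufficiently small $\eta>0$, let $\Psi$ be a Taylor polynomial of $u\mapsto\Phi(u_0+\delta^\eta u)$ of large fixed degree. Since $\delta^{-1}g\circ\Phi$ is tame, for all $|u|\le1$ we have
$$|\det D\Psi|\ge\delta^{b_0},\qquad|M_j(\Psi,\delta)|\le\delta^{b_j},\qquad|g\circ\Psi|\le2\delta .$$
These conditions define a subanalytic set of pairs $(\Psi,\delta)$ with $\delta>0$. It has $(0,0)$ in its closure, because $r_\nu\to0$. The curve selection lemma gives an analytic arc $(\Psi_t,\delta(t))$ in this set which tends to $(0,0)$. After replacing $t$ by a power, $\delta(t)\sim t^e$ with every $eb_j$ an integer. Truncating $\Psi_t$ in $t$ shows that $(e,eb_0,\dots,eb_m)$ is admissible. This contradicts the definition of $\sigma$. \qed

\section{Finiteness of the Jacobian Conditions}

We shall show that the exponents in a solution of \eqref{adm} can be deformed freely, provided that finitely many linear relations and inequalities among them are kept. Proving this in an ultrapower will give the required finiteness.

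A linear differential system $Lh=b$ is \emph{compatible} if $Sb=0$ for every syzygy $S$, that is, every operator with $SL=0$. Such a system and its derivatives are consistent affine relations among the derivatives of $h$. Its generic solution therefore generates a purely transcendental extension. By repeatedly adjoining such solutions to $\R(u_1,\dots,u_n)$, we get a formally real field $k_0$, with commuting derivations $\partial_1,\dots,\partial_n$, in which every compatible system is solvable.

Let $\PP=\bigcup_qk_0((t^{1/q}))$, with $\partial_it=0$. Let $\HH$, $k$ and $G$ be the ultrapowers of $\PP$, $k_0$ and $\Q$ along a nonprincipal ultrafilter on the indices $\nu$. Each nonzero $x\in\HH$ has a leading term $\mathrm{lc}(x)\,t^{v(x)}$, with $\mathrm{lc}(x)\in k$ and $v(x)\in G$, and $v(\partial_ix)\ge v(x)$. For a tuple, $v$ is the minimum over its entries. We call $x$ \emph{bounded} if $v(x)\ge0$, and \emph{infinitesimal} if $v(x)>0$.

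A series in $\R[W][[Z]]$ can be evaluated at bounded $W$ and infinitesimal $Z$, first in $\PP$ and then in $\HH$. This evaluation obeys the chain rule. We extend these functions by zero, and put $0^{-1}=0$. A \emph{term} is built from variables, and parameters in $k\cup t^G$, by these functions and the field operations. A \emph{formula} is a first-order statement about the valued field, written with terms. We use quantifier elimination for henselian fields of residue characteristic zero with analytic structure \cite{CLR,CL}:
\begin{quote}
Every formula is equivalent to a Boolean combination of statements in $k$ about the leading coefficients of finitely many terms, and of integer linear inequalities between their valuations.
\end{quote}
Formulas do not involve the derivations. We apply them to jets $\mathbf a=(\partial^\beta a)_{|\beta|\le N}$ of elements $a\in\HH^n$, with $N$ as large as is needed. We write $z=(z_\beta)$ for a general point of the same space, and $B_\gamma(z)=\{z':v(z'-z)>\gamma\}$.

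For a $\Q$-linear map $\lambda:G\to G$, let $\varphi^\lambda$ be the formula $\varphi$ with each parameter $t^\gamma$ replaced by $t^{\lambda\gamma}$. By \emph{almost all} $\lambda$ we mean all those that are positive on some fixed finite set of positive elements.

\begin{propn}\label{transfer}
Let $y\in\HH^n$ be infinitesimal, and suppose that the formula $\varphi$ holds throughout some ball $B_\gamma:=B_\gamma(\mathbf y)$. Then for almost all $\lambda$ there is $a\in\HH^n$ such that $\varphi^\lambda(\mathbf a)$ holds.
\end{propn}

For $\gamma\ge0$, let $\mathcal A_\gamma$ be the class of terms without inverses in which every series has its arguments in its domain throughout $B_\gamma$. The chain rule defines partial derivatives in $z$ on this class. It also defines total derivatives $\partial_iP$, which satisfy $(\partial_iP)(\mathbf a)=\partial_i(P(\mathbf a))$. Let $v_l(P)$ be the least valuation of a Taylor coefficient of $P$ of degree $l$ at $\mathbf y$. Since $[\partial/\partial z_\beta,\partial_i]=\partial/\partial z_{\beta-e_i}$, we have
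\begin{equation}\label{mono}
v_l(\partial_iP)\ge v_l(P).
\end{equation}
We need the following form of a finiteness lemma of Denef and van den Dries \cite{DD}.

\begin{lemma}\label{rep}
Let $P\in\mathcal A_\gamma$ be not identically zero on $B_\gamma$. Then $e=\min_l(v_l(P)+l\gamma)$ exists and equals $\inf_{B_\gamma}v(P)$. Moreover,
$$P(z+t^\gamma U)=t^ef(W(z),Z(z),U)$$
for $z\in B_\gamma$ and infinitesimal $U$. Here $f\in\R[W][[Z,U]]$, and $W,Z$ are tuples in $\mathcal A_\gamma$ which are respectively bounded and infinitesimal on $B_\gamma$.
\end{lemma}

\emph{Proof:} Suppose first that there is such a representation with some exponent in place of $e$. The coefficients $f_\alpha$ of $f$ in $U$ generate an ideal of the Noetherian ring $\R[W][[Z]]$. So, for some $K$, we have $f=\sum_{|\alpha|\le K}f_\alpha h_\alpha$, where $h_\alpha\in\R[W][[Z,U]]$ equals $U^\alpha$ up to terms of degree greater than $K$ in $U$. Thus
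$$P(z+t^\gamma U)=\sum_{|\alpha|\le K}P_\alpha(z)\,h_\alpha,\qquad P_\alpha\in\mathcal A_\gamma .$$
Take $U=t^\epsilon U_0$, with $U_0$ a generic vector over $k$ and $\epsilon\in G$ positive and arbitrarily close to $0$. This shows that $\min_\alpha v(P_\alpha(z))=\inf_{B_\gamma}v(P)$ for every $z\in B_\gamma$. At $z=\mathbf y$ the minimum is $e$. Adding the terms $t^{-e}P_\alpha$ to $W$ gives the stated representation. If $P$ vanishes on $B_\gamma$, the same argument allows any exponent.

The lemma now follows by induction on the construction of $P$. Sums and products are immediate. Bounded arguments of a series have representations with exponent $0$, and these can be substituted into the series, after separating the value at $U=0$ as a new argument. \qed

\medskip
\emph{Proof of Proposition \ref{transfer}:} Call $\gamma\ge0$ \emph{good} if the conclusion holds for every formula that is true throughout $B_\gamma$. The good elements form an initial segment of $G_{\ge0}$. We must show that they exhaust it.

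\emph{Step 1: zero is good.} The ball $B_0$ contains the jet of $a=0$. By quantifier elimination, it suffices to show that for a term without variables, almost all $\lambda$ preserve the leading coefficient and act on the valuation by $\lambda$.

By Perron's lemma, any finitely many positive elements of $G$ lie in a monoid generated by $\Q$-independent positive elements $\gamma_1,\dots,\gamma_r$. By induction, a term without variables equals $t^ef(t^{\gamma_1},\dots,t^{\gamma_r})$ for such a family. Here $f$ is a power series over a finitely generated $\R$-subalgebra of $k$, and either $f=0$ or $f(0)\ne0$. To arrange the last property, write a nonzero $f$ as a finite sum of distinct monomials times series with nonzero constant term, factor out the monomial of least valuation, and enlarge the monoid. These manipulations use finitely many positivity conditions, so they remain valid for almost all $\lambda$.

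\emph{Step 2: a finite system of equations.} Suppose that some element is not good. Let $\mathcal Q_N$ be the $k$-vector space of terms $Q$ in $(z_\beta)_{|\beta|\le N}$ such that, for all sufficiently large good $\gamma$, we have $Q\in\mathcal A_\gamma$ and $v(Q)>\gamma$ on $B_\gamma$. By Lemma \ref{rep}, this means that $v_0(Q)>\gamma$ and $v_l(Q)+l\gamma\ge\gamma$ for $l\ge1$.

The linear part of such a $Q$ at $\mathbf y$ is bounded. Let $\bar Q$ be its reduction modulo infinitesimals. This is a linear form over $k$, which we also regard as a differential operator. Lemma \ref{rep} gives
\begin{equation}\label{lin}
v\big(Q(z)-Q(z')-\bar Q(z-z')\big)>v(z-z')\qquad(z\ne z'\text{ in }B_\gamma).
\end{equation}
By \eqref{mono}, $\partial_i\mathcal Q_N\subset\mathcal Q_{N+1}$, and $\overline{\partial_iQ}=\partial_i\circ\bar Q$. So the spaces $J_N=\{\bar Q:Q\in\mathcal Q_N\}$ form a graded submodule of a free module of rank $n$ over the Noetherian ring $\bigoplus_Nk[\partial]_{\le N}$. Hence there is a finite tuple $Q=(Q^l)$, with $Q^l\in\mathcal Q_{N_l}$, such that \emph{every} $J_N$ is spanned by the $\partial^\beta\bar Q^l$ with $|\beta|+N_l\le N$.

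Each $v(Q^l(\mathbf y))$ exceeds every good element. So we can fix $\gamma_1\le v(Q(\mathbf y))$ which is not good. After subtracting elements of $kt^{\gamma_1}$ from the $Q^l$, we have $v(Q(\mathbf y))>\gamma_1$. Let the rows of the matrix $S$ over $k[\partial]$ generate the syzygies of $\bar Q$, and put $R=SQ$. Then $\bar R=0$ and $v(R(\mathbf y))>\gamma_1$.

We shall reach a contradiction by showing that $\gamma_1$ is good. Let $\varphi$ hold on $B_{\gamma_1}$, and take $N$ large enough for $\varphi$, $Q$ and $R$.

\emph{Step 3: enlarging the ball.} Choose a tuple $\mathbf Q$ of the $\partial^\beta Q^l$ in $\mathcal Q_N$ whose reductions form a basis of $J_N$. Choose a subtuple $z^\circ$ of the coordinates which completes it to a basis of all linear forms. Let $\gamma$ be a large good element. For $z\in B_\gamma$ there is a unique $z^\sharp\in B_\gamma$ which has the same coordinates $z^\circ$ and satisfies $\mathbf Q(z^\sharp)=0$. Its existence follows from the formal implicit function theorem applied to the representation of $t^{-\gamma}\mathbf Q$ in Lemma \ref{rep}, which also shows that $z^\sharp$ has entries in $\mathcal A_\gamma$. Uniqueness follows from \eqref{lin}, as does
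\begin{equation}\label{dist}
v(z-z^\sharp)=v(\mathbf Q(z)).
\end{equation}

Suppose that $P\in\mathcal A_\gamma$ depends only on $z^\circ$ and is not identically zero. We claim that its leading term is constant on $B_\gamma$ for all large good $\gamma$. The least $l$ minimising $v_l(P)+l\gamma$ does not increase with $\gamma$, so it is eventually constant. If this constant $l$ were positive, a suitable partial derivative of $t^{-v_l(P)}P$ of order $l-1$ would lie in $\mathcal Q_N$. Its reduction would be a nonzero element of $J_N$ involving only $z^\circ$, which is impossible. So $l=0$, and the claim follows from Lemma \ref{rep}.

By induction, for \emph{every} term $P$ in these variables and all large good $\gamma$, the function $P(z^\sharp)$ is given by an element of $\mathcal A_\gamma$, and either vanishes or has constant leading term on $B_\gamma$. Indeed, a function with constant leading term can be inverted by a geometric series. Arguments with constant leading terms lie in the domain of a series either everywhere or nowhere. The result again depends only on $z^\circ$, so the claim applies to it. By quantifier elimination, any given formula that holds at $\mathbf y^\sharp$ therefore holds at $z^\sharp$ for all $z\in B_\gamma$, once the good element $\gamma$ is large enough.

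By \eqref{dist} and \eqref{lin}, $\varphi$ holds on $B_{\gamma_1}(\mathbf y^\sharp)$, and $v(R(\mathbf y^\sharp))>\gamma_1$. So the same is true with $z^\sharp$ in place of $\mathbf y^\sharp$. Using \eqref{dist} and \eqref{lin} again, for all $z\in B_\gamma$ we have
\begin{equation}\label{cert}
v(\mathbf Q(z))>\gamma_1\ \Longrightarrow\ \varphi(z),\qquad\quad v(R(z))>\min\big(v(\mathbf Q(z)),\gamma_1\big).
\end{equation}

\emph{Step 4: solving the equations.} Consider the statement that, throughout $B_\gamma(z)$, all series in $Q$ have their arguments in their domains, $v(Q)>\gamma$, and \eqref{lin} and \eqref{cert} hold. This is a formula in $z$, and it is true on $B_\gamma$. Since $\gamma$ is good, for almost all $\lambda$ its transform holds at the jet of some $a\in\HH^n$. We now suppress $\lambda$, noting that it leaves $\bar Q$ and $S$ unchanged.

By \L o\'s's theorem, the same statement holds in $\PP$ for an ultrafilter-large set of indices $\nu$. We may also assume that $S$ generates the syzygies of $\bar Q$ at these indices, since this is certified by a finite Gr\"obner basis computation. Fix such an index, and choose $q$ so that $a$ and all the parameters lie in $k_0((t^{1/q}))$.

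Suppose that $e:=v(Q(\mathbf a))\le\gamma_1$, and write $Q(\mathbf a)=t^eb+\cdots$ with $b$ a vector over $k_0$. Differentiation does not lower valuations, so $v(\mathbf Q(\mathbf a))\ge e$. Then \eqref{cert} gives $v(SQ(\mathbf a))>e$, that is, $Sb=0$. Hence there is $h\in k_0^n$ with $\bar Qh=-b$. Replace $a$ by $a+t^eh$. Its jet stays in the same ball because $e>\gamma$, and by \eqref{lin} the valuation $v(Q(\mathbf a))$ increases by at least $1/q$.

After finitely many steps $v(Q(\mathbf a))>\gamma_1$, and then $\varphi(\mathbf a)$ holds by \eqref{cert}. Collecting these solutions over $\nu$ gives a solution in $\HH^n$. So $\gamma_1$ is good. \qed

\medskip
\emph{Proof of Theorem \ref{general}(b):} To treat both assertions together, let $\pi_j$ and $g$ have components in $\R[b][[x]]$. The parameter $b$ is either absent, or is the list of coefficients of the polynomials. Let $\mathcal W_b\subset\R^{m+2}$ be the closure of the set of positive multiples of admissible vectors. Enumerate as $C_1,C_2,\dots$ the cones defined by finitely many homogeneous rational linear equations and strict inequalities.

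We claim that there is $M$ such that, for every $b$, each admissible vector lies in some $C_i\subset\mathcal W_b$ with $i\le M$. If not, choose $b_\nu$, an admissible vector $w_\nu$, and a corresponding map $\Phi_\nu$, for which this fails with $M=\nu$. These define $b$ over $k$, a vector $w\in G^{m+2}$, and an infinitesimal $y\in\HH^n$. The conditions $v(y)>0$ and \eqref{adm} are a formula in the first jet of $y$. By continuity it holds on a ball, so Proposition \ref{transfer} applies.

By Fourier--Motzkin elimination, the resulting vectors $\lambda(w)$ include all the $G$-valued points of some cone $C=C_i$ containing $w$, which we may take inside $\{e>0\}$. By \L o\'s's theorem, there are therefore arbitrarily large $\nu$ with the following property: $w_\nu\in C$, and for each rational $w'\in C$, the conditions \eqref{adm} for $b_\nu$ and $w'$ have an infinitesimal solution $a\in\PP^n$.

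Such a $w'$ belongs to $\mathcal W_{b_\nu}$. To see this, replace $t$ by a power and truncate, so that $w'$ is integral and $a=\sum_{l\ge1}a_lt^l$ is a polynomial. Then \eqref{adm} follows from finitely many real polynomial equations, and one inequation, on the first jets of the $a_l\in k_0^n$. Since $k_0$ is formally real, the Artin--Lang theorem gives a homomorphism to $\R$ from the algebra generated by the derivatives of the $a_l$ of order at most $K+1$, which preserves the inequation. Let $\Phi_l(u)$ be polynomials having the resulting derivatives at $0$. The map $\Phi=\sum\Phi_l(u)t^l$ satisfies the inequation at $u=0$, and the equations up to $O(|u|^{K+1})$. Given a positive integer $L$, take $K$ large. Then $\Phi(t^L,tu)$ shows that $Lw'+(0,n,0,\dots,0)$ is admissible. Letting $L\to\infty$ gives $w'\in\mathcal W_{b_\nu}$.

Thus $w_\nu\in C_i\subset\mathcal W_{b_\nu}$ for some $\nu\ge i$, a contradiction. This proves the claim.

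It follows that each $\mathcal W_b$ is the union of some of the cones $\overline{C_1},\dots,\overline{C_M}$. Its slice at $e=1$ is a finite union of rational polyhedra contained in $\{w_0\ge0,\ w_j\le n_j\}$. These contain no lines, so $\sigma(c)$ is the maximum of $\sum c_jw_j-w_0$ over their vertices. \qed

\section{Application to the Averaging Operator}

If the functions $f_j\ge0$ are constant on the cubes of a $\delta$-grid, then a decomposition into dyadic level sets gives
\begin{equation}\label{func}
\int_{|x|<r,\ |g(x)|\le\delta}\ \prod_jf_j(\pi_jx)\,dx\lesssim(\log1/\delta)^m\,\mathbf A_r(\delta)\prod_j\|f_j\|_{1/c_j}.
\end{equation}
Indeed, when the norms are $1$, all values are at most $\delta^{-C}$, and the values below a high power of $\delta$ are negligible.

\medskip
\emph{Proof of Theorem \ref{main}:} Take $m=2$, $g=0$ and $c=(1/p,1-1/q)$. By Theorem \ref{general}(b), it is enough to show that $\overline{\mathcal R}=\{\sigma(c)\le0\}$. If $T$ is bounded and $a\ge0$ is positive at $0$, then $\mathbf A_r(\delta)\lesssim1$ for small $r$, so $\sigma(c)\le0$. Conversely, let $\sigma(c)\le0$. We may assume that $c_1+c_2>1$, since H\"older's inequality handles the other case.

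Let $\gamma^j_{s}$ be translation by $s$ along the fibres, in coordinates for which $\pi_j$ is a projection. Put $\gamma(x,s)=\gamma^1_{s_1}\gamma^2_{s_2}x$. By \cite[Section 8]{CNSW}, one of the following holds.
\begin{itemize}
\item[(i)] There is a submanifold $V\ni0$ of positive codimension with $\dist(\gamma(x,s),V)=O((|x|+|s|)^K)$ for $x\in V$ and all $K$.
\item[(ii)] For some $\kappa>0$, the operator $F\mapsto\int F(\gamma(x,s))\,\chi(x,s)\,ds$ maps $L^2$ to $H^\kappa$ for all smooth $\chi$ supported near $0$.
\end{itemize}
In case (i), take $\Omega=N_\delta(V\cap B(0,\delta^{1/K}))$. Moving along the fibres through a distance $\delta^{1/K}$ enlarges its measure by a bounded factor. So $|N_\delta\pi_j\Omega|\lesssim\delta^{-n/K}|\Omega|$, while $|\Omega|\lesssim\delta$. This gives $\mathbf A_r(\delta)\gtrsim\delta^{2n/K+1-c_1-c_2}$, which contradicts $\sigma(c)\le0$ for large $K$.

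So (ii) holds. In \eqref{T}, substitute $\gamma^2_{s_2}x$ for $x$ and average over $s$. This gives $|\langle Tf,h\rangle|\lesssim\|f\|_2\|h\|_{H^{-\kappa}}$, and the roles of $f$ and $h$ may be exchanged. Let $f_k,h_l$ be Littlewood--Paley pieces, and put $\delta=2^{-\max(k,l)}$. Each of $|f_k|$, $|h_l|$ is dominated by a function constant on $\delta$-cubes, with norm controlled by that of $f$ or $h$. So, by \eqref{func} and Theorem \ref{general}(a), if $a$ has sufficiently small support,
$$|\langle Tf_k,h_l\rangle|\lesssim\delta^{-\varepsilon}\|f\|_{1/c_1}\|h\|_{1/c_2},\qquad|\langle Tf_k,h_l\rangle|\lesssim\delta^{\kappa}\|f\|_2\|h\|_2 .$$
Given $0<\theta<1$, choose $\varepsilon<\theta\kappa$, interpolate, and sum over $k$ and $l$. This shows that $(1-\theta)(\frac1p,\frac1q)+\theta(\frac12,\frac12)\in\mathcal R$. Now let $\theta\to0$. \qed

\medskip
To see that $\mathcal R$ need not be closed, consider the localisation of
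$$Tf(y,s_1,s_2)=\int f(\tau,\,y+s_1s_2\tau)\,d\tau .$$
The function $s_1s_2$ pushes Lebesgue measure forward to a density with a logarithmic singularity. The $L^{3/2}\to L^3$ bound for the planar Radon transform and H\"older's inequality therefore give $T:L^{3/2}\to L^q$ for all $q<3$. However, if $f$ is the indicator of $[-1,1]\times[-\delta,\delta]$, then $Tf\gtrsim1$ on a set of measure $\sim\delta^2\log(1/\delta)$. So even the restricted weak-type estimate fails at $q=3$.

\section{Application to Fourier Restriction}

\emph{Proof of Theorem \ref{restr}:} We apply Theorem \ref{general} with $x=(s_1,\dots,s_q)$, $\pi_jx=s_j$, $g(x)=\sum_j(-1)^j\Gamma(s_j)$, $c_j=1/p$ and $\delta=1/R$. We shall show that
$$\beta(1/p)=\frac{n'+\sigma(1/p,\dots,1/p)}{q}$$
gives the stated bounds. Its other properties then follow from Theorem \ref{general}(b). Write $\|\mathcal E\|$ for the norm in the theorem.

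Majorise the indicator of $B(0,R)$ by a nonnegative function with Fourier support in $B(0,\delta)$, and expand the $q$th power. This gives
$$\|\mathcal Ef\|^q_{L^q(B(0,R))}\lesssim R^{n'}\int_{|g|\le\delta}\prod_j|f(s_j)|\,dx .$$
We may replace $|f|$ by its averages over $\delta$-cubes, if we relax the constraint to $|g|\le C\delta$. By \eqref{func}, $\|\mathcal E\|^q\lesssim R^{n'}(\log R)^q\mathbf A_{Cr}(C\delta)$.

Conversely, let $\Omega\subset B(0,r/2)$ with $|g|\le\delta$ on $\Omega$, and put $F_j=N_\delta\pi_j\Omega$. Take a smooth $\psi$ supported in the unit ball, with $\hat\psi\ge0$ everywhere and $\hat\psi\ge1$ on the unit ball. By Fourier inversion and H\"older's inequality,
$$R^{n'}|\Omega|\le R^{n'}\int\hat\psi(Rg(x))\prod_j\chi_{F_j}(s_j)\,dx\lesssim\int_{B(0,R)}\prod_j|\mathcal E\chi_{F_j}|\le\|\mathcal E\|^q\prod_j|F_j|^{1/p}.$$
So $\|\mathcal E\|^q\gtrsim R^{n'}\mathbf A_{r/2}(\delta)$, and Theorem \ref{general}(a) completes the proof. \qed

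\end{document}
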